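\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bs}{\setminus}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\e}{\epsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Knotted complex lines in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a topologically knotted proper holomorphic embedding of $\C$ into $\C^2$, answering a question from Kirby's problem list. More generally, every proper holomorphic embedding of a connected open Riemann surface into $\C^2$ is a limit of embeddings whose complements have nonabelian, infinitely generated fundamental groups. We also show that the disc has an unknotted proper holomorphic embedding into $\C^2$.
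\end{abstract}

\maketitle

\section{Introduction}

Every polynomial embedding $\C\hra\C^2$ can be straightened by a polynomial automorphism (Abhyankar and Moh \cite{AM}, Suzuki \cite{Suz}). It is a long-standing question whether at least the topological content of this theorem survives for entire maps: {\em can a proper holomorphic embedding $\C\hra\C^2$ be knotted?} (See Kirby \cite[Problem 4.102]{Kirby}.) An embedding is called {\em knotted} if no homeomorphism of $\C^2$ takes its image to $\C\times\{0\}$.

Baader, Kutzschebauch and Wold \cite{BKW} found a knotted proper holomorphic embedding of the unit disc $\D$. Two questions remained, and both are listed as open in Forstneri\v c's survey \cite[\S 2.4]{F18}:
\begin{itemize}
\item[(a)] is there a knotted proper holomorphic embedding $\C\hra\C^2$?
\item[(b)] is there an unknotted proper holomorphic embedding $\D\hra\C^2$?
\end{itemize}
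We answer both affirmatively. Our main result concerns (a). For a module $M$ over $\Z[t,t^{-1}]$, let $M\rtimes\Z$ be the semidirect product in which $1\in\Z$ acts by $t$.

\begin{theorem}\label{main}
Let $Y$ be a connected closed complex curve without singularities in $\C^2$, and let $M$ be a countable $\Z[t,t^{-1}]$-module on which $t-1$ acts bijectively. Given a compact set $K\subset\C^2$ and $\e>0$, there are a domain $\Omega\supset K\cup Y$ and a biholomorphic map $\Phi\colon\Omega\to\C^2$ such that $|\Phi-\id|<\e$ on $K$ and the group $\pi_1(\C^2\bs\Phi(Y))$ surjects onto $M\rtimes\Z$.
\end{theorem}

The whole curve $Y$ lies in $\Omega$, so $\Phi(Y)$ is a closed curve biholomorphic to $Y$. Theorem \ref{main} is proved in \S\ref{sec:proof}.

\begin{corollary}\label{cor}
Every proper holomorphic embedding of a connected open Riemann surface into $\C^2$ can be approximated, uniformly on compacts, by proper holomorphic embeddings whose complements have nonabelian and not finitely generated fundamental groups. In particular, there is a knotted proper holomorphic embedding $\C\hra\C^2$.
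\end{corollary}

\begin{proof}
Let $M$ be the direct sum of countably many copies of $\Z/3$, with $t=-1$. The group $M\rtimes\Z$ surjects onto the symmetric group $S_3$. It is not finitely generated, since any finite subset lies in $M_0\rtimes\Z$ for a finite subgroup $M_0\subset M$. Apply Theorem \ref{main} to the image of the embedding. For the last statement, recall that the complement of $\C\times\{0\}$ has fundamental group $\Z$.
\end{proof}

Question (b) turns out to be much easier. It is settled in \S\ref{sec:disc}.

\begin{theorem}\label{disc}
There are a proper holomorphic embedding $f\colon\D\hra\C^2$ and a diffeomorphism of $\C^2$ taking $f(\D)$ onto $\C\times\{0\}$.
\end{theorem}

We now review earlier work and outline the proof of Theorem \ref{main}.

Holomorphic embeddings $\C\hra\C^2$ that cannot be straightened by a holomorphic automorphism were found by Forstneri\v c, Globevnik and Rosay \cite{FGR}. Buzzard and Forn\ae ss \cite{BF} obtained one with hyperbolic complement, and there are uncountably many holomorphic equivalence classes \cite{DKW}. The obstructions in these papers are analytic. On the topological side, the closest result is the knotted disc of \cite{BKW}; see also Hayden \cite{Hay} for exotically knotted complex curves. The disc in \cite{BKW} is cut out of a larger curve by a Fatou--Bieberbach domain. We borrow the idea of producing knotting inside such a domain, but to obtain $\C$ we cannot afford to cut anything off the curve.

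Our starting point is the method by which Forstneri\v c and Wold \cite{FW}, building on Wold \cite{Wold}, embedded bordered Riemann surfaces. They expose boundary points of a curve, apply a shear adapted to the exposed points, and pass to a Fatou--Bieberbach limit which leaves the complex structure of the curve unchanged. We expose boundary points of the {\em ambient} compact sets, using the version of their technique due to Diederich, Forn\ae ss and Wold \cite{DFW}. Our shears do not move a boundary to infinity. They make a twisted cohomology class extend across the exposed cap.

The classes in question describe homomorphisms of the fundamental group to $M\rtimes\Z$; for $M=\Z/3$ they correspond to Fox colourings. We show that a class on a connected polynomially convex set $K$ extends to an arbitrarily large ball, after the ball has been moved by an automorphism close to the identity on $K$ (Theorem \ref{extension}). The proof uses the bumps and handles of Oka theory \cite{HL,F03}. The main new step is the extension across one convex cap (Theorem \ref{cap}). Shears prescribed along arcs by Mergelyan's theorem appear in \cite{Wold}, and shears by high powers in \cite{GS}.

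Each approximating curve is the image of $Y$ by an automorphism, so it is unknotted when $Y$ is a line. The limit can still be knotted, because every relation that threatens the class is destroyed by letting further sheets of the curve pass through it.

\begin{example}
Let $M$ be the free module of countably infinite rank over $\Z[t,t^{-1},(t-1)^{-1}]$. Every module allowed in Theorem \ref{main} is a quotient of $M$. Hence there is a single embedded line whose group surjects onto all the groups in the theorem, and in particular onto every dihedral group of order $2n$ with $n$ odd.
\end{example}

\begin{example}
If $Y\subset\C^2$ is the line given by Corollary \ref{cor}, the complement of $Y\times\C^{n-1}$ in $\C^{n+1}$ has the same fundamental group as $\C^2\bs Y$. So there are knotted proper holomorphic embeddings $\C^n\hra\C^{n+1}$ for all $n\ge1$.
\end{example}

\section{Twisted cohomology of the complement of a curve}\label{sec:coh}

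Let $Y$ and $M$ be as in Theorem \ref{main}. Choose an entire function $h$ with $Y=\{h=0\}$ and $dh\neq0$ on $Y$. Let $\cA$ be the pull-back by $h\colon\C^2\bs Y\to\C^*$ of the local system with stalk $M$ and monodromy $t$. Let $\cF$ be its extension by zero to a sheaf on $\C^2$. For an open or closed set $S\subset\C^2$ we write
\[
 H^q(S)=H^q(S;\cF),
\]
and similarly for pairs. If $\eta$ is an automorphism of $\C^2$, then $\eta^*\cF$ is the sheaf associated in the same way to the curve $\eta^{-1}(Y)$.

We use the following standard properties of sheaf cohomology \cite[Ch.\ II]{Bre}.
\begin{itemize}
\item {\em Continuity.} For compact $S$, the group $H^q(S)$ is the direct limit of the groups $H^q(O)$ over open neighborhoods $O$ of $S$. Likewise, the cohomology of a decreasing intersection of compact pairs is the direct limit of their cohomologies.
\item {\em Gluing.} The Mayer--Vietoris sequence holds for closed sets $S,S'$. In particular, classes on $S$ and $S'$ that agree on $S\cap S'$ are restrictions of a class on $S\cup S'$.
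\item For compact sets $S'\subset S$ we have
\begin{equation}\label{rel}
 H^q(S,S')=H^q_c\bigl(S\bs(S'\cup Y);\cA\bigr).
\end{equation}
\end{itemize}

\begin{lemma}\label{coh}
{\rm (a)} If $O$ is open, then $H^q(O)=H^q(O\bs Y;\cA)$.

{\rm (b)} Let $S'\subset S$ be compact and put $W=S\bs(S'\cup Y)$. Assume that $W$ is either a manifold of dimension at most one, or a connected orientable surface containing a loop on which $h$ has winding number $\pm1$. Then $H^2(S,S')=0$. In particular, every class in $H^1(S')$ extends to $S$.

{\rm (c)} Let $S$ be closed and let $T$ be a compact convex set disjoint from $Y$. If $S\cap T$ is connected or empty, then the restriction $H^1(S\cup T)\to H^1(S)$ is injective.
\end{lemma}

\begin{proof}
(a) A point of $Y$ has a basis of neighborhoods $O$ such that $O\bs Y$ retracts onto a circle on which $\cA$ has monodromy $t$. The cohomology of this circle consists of the kernel and the cokernel of $t-1$, and both vanish. Thus $\cF$ is the total direct image of $\cA$ under the inclusion $\C^2\bs Y\hra\C^2$.

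(b) We use \eqref{rel}. The first case is clear. In the second, Poincar\'e duality gives $H^2_c(W;\cA)=H_0(W;\cA)$, which is a quotient of $M/(t-1)M=0$.

(c) The sheaf $\cF$ is constant on $T$. Hence $H^1(T)=0$ and the map $H^0(T)\to H^0(S\cap T)$ is onto. Apply the Mayer--Vietoris sequence.
\end{proof}

\section{Extension across a convex cap}\label{sec:cap}

We begin with a lemma in one variable. It provides an arc along which a high power of a polynomial passes from small to large values without oscillating.

\begin{lemma}\label{arc}
Let $\sigma\subset\C$ be a compact segment and $q$ a polynomial. Assume that $|q|\ne1$ at the endpoints of $\sigma$, and that $1$ is a regular value of the restriction of $|q|$ to $\sigma$. Let $N$ be a neighborhood of the finite set $\sigma\cap\{|q|=1\}$, let $\theta\in\R$, and let $0<\delta<\rho$. For all large $k$ there is a Jordan arc with the same endpoints as $\sigma$, equal to $\sigma$ outside $N$, on which $q^k$ takes values in
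\[
 \{|u|\le\delta\}\ \cup\ e^{i\theta}\R_+\ \cup\ \{|u|\ge\rho\}.
\]
\end{lemma}

\begin{proof}
Near a point of $\sigma\cap\{|q|=1\}$, the function $s=\log q$ is a local coordinate in which $\sigma$ crosses the axis $\re s=0$ transversely. Choose a small rectangle in this coordinate, centered at the point and contained in $N$, which $\sigma$ crosses once from its left side to its right side. For large $k$ the rectangle contains a horizontal line with $k\im s\equiv\theta\pmod{2\pi}$. Replace the part of $\sigma$ in the rectangle by a path that follows the left side, then this line, and then the right side. Do this at each of the finitely many points.

On the horizontal pieces we have $q^k\in e^{i\theta}\R_+$. On the rest of the arc, $|q|$ is bounded away from $1$ independently of $k$.
\end{proof}

Let $(z,w)$ be the coordinates on $\C^2$. For $K\subset\C^2$, $a\in\C$ and $A\subset\C$ we write
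\[
 K_a=\{w\colon(a,w)\in K\},\qquad K|_A=K\cap(A\times\C).
\]

\begin{theorem}\label{cap}
Let $K\subset\C^2$ be a compact set such that $K\cap\{\re z\ge0\}$ is convex, and put $K^-=K\cap\{\re z\le0\}$. Let $O$ be an open neighborhood of $K^-$ and let $\alpha\in H^1(O)$. There are automorphisms $\eta$ of $\C^2$, arbitrarily close to the identity on $K^-$, for which some class in $H^1(\eta(K))$ agrees with $\alpha$ on $\eta(K^-)$.
\end{theorem}

\begin{proof}
Choose a closed disc $Q\subset\C$ centered at $0$ with $K\subset\C\times\Int Q$. We are free to replace $Y$, $O$ and $\alpha$ by their pull-backs under an automorphism that is close to the identity on $K$.

\smallskip
{\em Step 1: An extra sheet of $Y$.}
If $w$ is bounded on $Y$, then $z$ is proper on $Y$, and Liouville's theorem shows that $Y$ is a line $w=\mathrm{const}$. So, after a small linear shear, we may assume that $w$ is unbounded on $Y$. Choose a point $(z_*,w_*)\in Y$ with $w_*\notin Q$ near which $Y$ is a graph $z=\varphi(w)$.

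The hypotheses persist if the dividing line $\re z=0$ is moved slightly to the right, and the conclusion becomes stronger. We may therefore assume that $\re z_*\ne0$. Choose a compact segment $I\subset i\R$ and a number $X>1$ such that the projection of $K$ to the $z$-plane lies in the interior of the rectangle $I+[-X,X]$.

The shears $(z,w)\mapsto(z+(w/w_*)^k,w)$ tend to the identity on $K$ as $k\to\infty$. The preimage of $Y$ under such a shear contains the graph $z=\varphi(w)-(w/w_*)^k$. With $w=w_*e^{s/k}$, the right hand side tends to $z_*-e^s$ locally uniformly in $s$. Since $z_*\notin I$, Hurwitz's theorem shows that for large $k$ this graph meets every line $z=a$, $a\in I$, transversely at a point near $(a,w_*)$. Thus we may assume the following:
\begin{equation}\label{sheet}
 \text{for every $a\in I$, the function $h(a,\cdot)$ has a simple zero outside $Q$.}
\end{equation}
As $Y$ is connected, it follows that all slices $Y_a$ $(a\in\C)$ are discrete.

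\smallskip
{\em Step 2: Local extension to entire fibers.}
Fix $a\in I$. The slice $K_a$ is convex. Choose a compact convex set $P\subset\Int Q$ with $K_a\subset\Int P$ and $\{a\}\times P\subset O$; take $P=\emptyset$ if $K_a=\emptyset$. Let $Q'$ be a closed disc centered at $0$ whose interior contains $Q$ and a zero as in \eqref{sheet}.

The domain $\Int Q'\bs(P\cup Y_a)$ is connected, and it contains a loop on which $h(a,\cdot)$ winds once. We work for the moment in the fiber $z=a$. By Lemma \ref{coh}(b) we have $H^2(Q',P\cup bQ')=0$. The exact sequence of the triple $(Q',P\cup bQ',bQ')$ shows that the restriction
\[
 H^1(Q',bQ')\to H^1(P\cup bQ',bQ')=H^1(P)
\]
is onto. So $\alpha|_{\{a\}\times P}$ comes from a class in $H^1(Q',bQ')$.

By continuity there are a closed disc $U$ centered at $a$, with $U\times P\subset O$, and a class in $H^1(U\times Q',U\times bQ')$ which restricts to $\alpha$ on $U\times P$. We extend this class by zero to $U\times\C$. After shrinking $U$ we also have $K_z\subset\Int P$ for all $z\in U$.

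By compactness we can subdivide $I$ by points $a_0,\dots,a_r$, listed from bottom to top, into segments $I_j=[a_{j-1},a_j]$, each lying in the interior of such a disc $U_j$. Let $P_j$ be the corresponding convex sets, and let $Q'$ now denote the largest of the corresponding discs. We have $U_j\times P_j\subset O$, and we have classes $\alpha_j\in H^1(U_j\times\C)$ with
\begin{equation}\label{alphaj}
 \alpha_j=\alpha\ \text{ on } U_j\times P_j,\qquad
 \alpha_j=0\ \text{ on } U_j\times(\C\bs\Int Q').
\end{equation}

\smallskip
{\em Step 3: Contracting the slices over the division lines.}
Put
\[
 J_j=a_j+[0,X],\qquad S_j=I_j+[0,X],\qquad R=I+[-X,0].
\]
The set $Y|_{J_j}$ is a countable union of points and smooth arcs. Hence we can choose $p_j\in\Int Q$ such that $J_j\times\{p_j\}$ misses $Y$. If $K_{a_j}\ne\emptyset$, then $0<j<r$, and we take $p_j\in\Int(P_j\cap P_{j+1})$.

Fix $\rho$ larger than the sum of the radii of $Q$ and $Q'$. Choose $\theta_j$ such that the segment $p_j+[0,\rho]e^{i\theta_j}$ misses $Y_{a_j}$. Let $\overline D(a,\delta)$ denote the closed disc with center $a$ and radius $\delta$, and put
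\[
 V_j=\overline D(a_j,\delta),\qquad
 W_j=\overline D(p_j,2\delta)+[0,\rho]e^{i\theta_j}.
\]
For small $\delta\in(0,\rho)$ the following hold:
\begin{itemize}
\item the sets $J_j\times\overline D(p_j,\delta)$ and $V_j\times W_j$ miss $Y$;
\item the discs $V_j$ are pairwise disjoint, and $V_{j-1}\cup V_j\subset U_j$;
\item $\overline D(p_j,2\delta)\subset Q$, and $K|_{V_j}=\emptyset$ whenever $K_{a_j}=\emptyset$.
\end{itemize}
Choose $0<\ell<\min\{\delta,1\}/3$ with $I_j+[0,2\ell]\subset U_j$ for all $j$. Put
\[
 b_j=a_j+\ell,\qquad J_j'=[b_j,a_j+X],\qquad
 C_j=[a_{j-1},b_{j-1}]\cup I_j\cup[a_j,b_j].
\]

On the comb $Z=R\cup\bigcup_jJ_j$ we define a continuous family of affine maps of $\C$. Over $R$ it is the identity. Over $J_j$ it is the homothety with center $p_j$ whose ratio decreases from $1$ at $a_j$ to a small positive number at $b_j$, and is constant on $J'_j$. These homotheties map the convex set $\Int(P_j\cap P_{j+1})$ into itself whenever $K_{a_j}\neq\emptyset$.

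Write the maps as $w\mapsto e^{f(z)}w+g(z)$ with $f=g=0$ on $R$, and approximate $f$ and $g$ on $Z$ by polynomials, using Mergelyan's theorem. This gives an automorphism $\lambda(z,w)=(z,\lambda_z(w))$ such that
\begin{itemize}
\item[(i)] $\lambda$ is as close to the identity on $K^-$ as we wish, and $\lambda(K^-)\subset O$;
\item[(ii)] $\lambda_z(K_z)\subset\Int P_j$ for $z\in C_j$;
\item[(iii)] $\lambda_z(Q)\subset\Int\overline D(p_j,\delta)$ for $z\in J_j'$.
\end{itemize}
We have no control of $\lambda$ inside the rectangles $S_j$. None is needed, since the classes $\alpha_j$ are defined on entire fibers.

\smallskip
{\em Step 4: A shear.}
Choose $0<\kappa<\ell/2$ so small that $\lambda_z(Q)\subset\overline D(p_j,\delta)$ for $z\in\overline D(b_j,2\kappa)$. Note that $\overline D(b_j,2\kappa)\subset V_j$. Consider the vertical segments
\[
 B_j=[b_{j-1}+i\kappa,\ b_j-i\kappa],\qquad j=1,\dots,r.
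\]
They are disjoint from $Z$, and $Z\cup\bigcup_jB_j$ has connected complement. By Runge's theorem there is a polynomial $q$ with $|q|<1$ on $Z$ and $|q|>1$ on $\bigcup_jB_j$. After multiplying $q$ by a constant close to $1$, we may assume that $1$ is a regular value of $|q|$ on each segment $[b_{j-1},b_j]$. Set
\[
 \eta(z,w)=\bigl(z,\lambda_z(w)+q(z)^k\bigr).
\]
For large $k$, conditions (i)--(iii) hold with $\eta$ in place of $\lambda$, and $\eta(B_j\times Q)$ is disjoint from $\C\times Q'$.

Apply Lemma \ref{arc} to the segment $[b_{j-1},b_{j-1}+i\kappa]$ with the angle $\theta_{j-1}$, and to $[b_j-i\kappa,b_j]$ with the angle $\theta_j$, taking $N$ small. For large $k$ the two resulting arcs, together with $B_j$, form a Jordan arc $\Gamma_j\subset I_j+[0,2\ell]$ from $b_{j-1}$ to $b_j$. Apart from its endpoints, $\Gamma_j$ lies in the interior of $S_j$.

Let $z$ lie on the modified piece of $\Gamma_j$ ending at $b_m$, where $m\in\{j-1,j\}$. Then $z\in V_m$ and $\lambda_z(Q)\subset\overline D(p_m,\delta)$. If $|q(z)^k|\ge\rho$, the set $\lambda_z(Q)+q(z)^k$ misses $Q'$. Otherwise it lies in $W_m$. Therefore
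\[
 \eta(\Gamma_j\times Q)\subset E_j:=
 \bigl(U_j\times(\C\bs\Int Q')\bigr)\cup(V_{j-1}\times W_{j-1})\cup(V_j\times W_j).
\]
The set $W_m\bs\Int Q'$ is connected. Indeed, each of its points can be moved in the direction $e^{i\theta_m}$, without entering $\Int Q'$, into the disc $\overline D(p_m+\rho e^{i\theta_m},2\delta)$, which misses $Q'$. Hence \eqref{alphaj} and two applications of Lemma \ref{coh}(c) give $\alpha_j=0$ on $E_j$.

\smallskip
{\em Step 5: Gluing.}
From now on the coefficient sheaf is $\eta^*\cF$. The arc $\Gamma_j$ divides $S_j$ into two closed Jordan regions. Let $G_j$ be the one containing $C_j$; then $G_j\subset U_j$. The class $\eta^*\alpha_j$ is defined on $G_j\times Q$, and by Step 4 it vanishes on $\Gamma_j\times Q$. Gluing it to the zero class over the other region gives a class $\alpha_j'\in H^1(S_j\times Q)$.

Let $A=R\cup\bigcup_j[a_j,b_j]$. By (i) and (ii) we have $\eta(K|_A)\subset O$, so the class $\gamma_0=\eta^*\alpha$ is defined on $K|_A$. By (ii) and \eqref{alphaj},
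\begin{equation}\label{agree}
 \alpha_j'=\gamma_0\quad\text{on } K|_{C_j}.
\end{equation}

Suppose that $\gamma_0$ has been extended to a class $\gamma_{j-1}$ on $K|_{A\cup S_1\cup\dots\cup S_{j-1}}$. This set meets $K|_{S_j}$ in $K|_{C_j}\cup T$, where $T=K|_{J'_{j-1}}$. (For $j=1$ the set $T$ is empty.) The set $T$ is convex, it misses $\eta^{-1}(Y)$ by (iii), and it meets $K|_{C_j}$ in the convex set $K|_{\{b_{j-1}\}}$. By \eqref{agree} and Lemma \ref{coh}(c), the classes $\gamma_{j-1}$ and $\alpha'_j$ agree on $K|_{C_j}\cup T$. They therefore glue to a class $\gamma_j$.

After $r$ steps we have a class on $K$ which equals $\eta^*\alpha$ on $K^-$. This proves the theorem.
\end{proof}

\section{Exposing boundary points and attaching handles}\label{sec:exposing}

In this section we pass from one convex cap to an arbitrarily large set.

\begin{theorem}\label{extension}
Let $K\subset\C^2$ be a connected polynomially convex compact set, let $\alpha\in H^1(K)$, and let $L$ be a compact set containing $K$ in its interior. For every $\e>0$ there is an automorphism $\eta$ of $\C^2$ such that $|\eta^{-1}-\id|<\e$ on $K$, $K\subset\Int\eta(L)$, and $\alpha$ extends to a class in $H^1(\eta(L))$.
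\end{theorem}

We shall use three known results.

\smallskip
(E) {\em Exposing of points} \cite[Theorems 1.1 and 1.3]{DFW}. Let $D\subset\C^2$ be a smoothly bounded strongly pseudoconvex domain with compact polynomially convex closure, and let $p\in bD$. There is an automorphism $\Xi$ of $\C^2$ such that $\Xi(\overline D)$ lies in the closed unit ball and meets the unit sphere only at $\Xi(p)=(1,0)$.

\smallskip
(J) {\em Interpolation} (\cite{F99}; \cite[Proposition 4.15.3]{F17}). Let $S\subset\C^2$ be compact and polynomially convex, let $p,p'\notin S$, and let $A\in GL_2(\C)$. There are automorphisms $\psi$, arbitrarily close to the identity on $S$, with $\psi(p)=p'$ and $d\psi_p=A$.

\smallskip
(H) {\em Passing a critical point} (\cite[Lemma 6.7]{F03}; \cite[\S 3.11]{F17}). A strongly plurisubharmonic exhaustion function on $\C^2$ can be approximated by one, $\varrho$, which is a Morse function with distinct critical values and has the following property at each critical point of positive index. Let $v$ be the critical value. For every small $c>0$ there are a number $c'\in(0,c)$, a smooth closed disc $\Delta$ of real dimension $1$ or $2$ that meets $\{\varrho\le v-c'\}$ exactly in its boundary, and a smooth strongly plurisubharmonic function $\tau$ on $\{\varrho<v+3c\}$ without critical values in $(0,2c]$, such that
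\begin{gather*}
 \{\varrho\le v-c\}\subset\{\tau\le0\}\subset\{\varrho\le v-c'\}\cup\Delta,\\
 \{\varrho\le v+c\}\subset\{\tau\le2c\}\Subset\{\varrho<v+3c\}.
\end{gather*}

\begin{proof}[Proof of Theorem \ref{extension}]
Extend $\alpha$ to an open neighborhood $O$ of $K$. Choose a connected polynomially convex compact neighborhood $K'\subset O\cap L$ of $K$. Fix $\e'>0$ so small that every automorphism $\eta$ with $|\eta-\id|<\e'$ on $K'$ satisfies
\[
 \eta(K')\subset O,\qquad K\subset\Int\eta(K'),\qquad |\eta^{-1}-\id|<\e\ \text{ on } K.
\]
Call a compact set $S\supset K'$ {\em good} if there are an automorphism $\eta$ with $|\eta-\id|<\e'$ on $K'$ and a class $\beta\in H^1(\eta(S))$ that agrees with $\alpha$ on $\eta(K')$. We must show that $L$ is good.

By continuity, $\beta$ extends to an open neighborhood of $\eta(S)$, and the extension agrees with $\alpha$ on a neighborhood of $\eta(K')$. Hence a good set has a good compact neighborhood, and $\eta$ may be replaced by any automorphism that is sufficiently close to it on $S$. A compact subset of a good set is good, provided it contains $K'$. Finally, a compact set with finitely many components is good as soon as the component containing $K'$ is good, because we can use the zero class on the other components.

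\smallskip
{\em Step 1: The noncritical case.}
Let $\sigma$ be a smooth strongly plurisubharmonic function whose sublevel sets $\{\sigma\le s\}$, $s_0\le s\le s_1$, are compact, polynomially convex, and contain $K'$ in their interior. Assume that all critical points with values in $[s_0,s_1]$ are nondegenerate local minima. We claim that if $\{\sigma\le s_0\}$ is good, then so is $\{\sigma\le s_1\}$.

Let $N_s$ be the component of $\{\sigma\le s\}$ containing $K'$. It is polynomially convex, and it is the closure of a strongly pseudoconvex domain that depends smoothly on $s$. Fix $s\in[s_0,s_1]$. By compactness of the interval, it suffices to show that $N_{s''}$ is good whenever $N_{s'}$ is good and $s'<s''$ are close to $s$.

For $p\in bN_s$ let $\Xi_p$ be given by (E). The set $\Xi_p(N_s)$ touches the unit sphere from inside at $(1,0)$, so its boundary is strongly convex there. Hence there is $c_p<1$ with the following property: for every compact domain $N$ that is sufficiently $\mathcal C^2$ close to $N_s$, the cap $\Xi_p(N)\cap\{\re z\ge c_p\}$ is convex and disjoint from $\Xi_p(K')$.

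Finitely many of the open sets $\Xi_p^{-1}(\{\re z>c_p\})$ cover $bN_s$. Denote their data by $\Xi_i,c_i$ $(i=1,\dots,m)$. Choose smooth functions $\chi_i\ge0$ supported in these sets, with sum $1$ near $bN_s$. In a fixed small neighborhood of $N_s$ put
\[
 N^i=\{\sigma\le s'+(s''-s')(\chi_1+\dots+\chi_i)\},\qquad i=0,\dots,m.
\]
Then $N^0=N_{s'}$ and $N^m=N_{s''}$, and all $N^i$ are $\mathcal C^2$ close to $N_s$. Moreover,
\[
 \Xi_i(K')\subset\Xi_i(N^i)\cap\{\re z\le c_i\}\subset\Xi_i(N^{i-1}).
\]

Suppose that $N^{i-1}$ is good, with data $\eta$ and $\beta$. Apply Theorem \ref{cap} to the set $\Xi_i(N^i)$, with the dividing line $\re z=c_i$, the curve $\Xi_i(\eta^{-1}(Y))$, and the class $(\eta\circ\Xi_i^{-1})^*\beta$. Let $\eta'$ be the resulting automorphism. If $\eta'$ is sufficiently close to the identity on $\Xi_i(N^i)\cap\{\re z\le c_i\}$, then $\eta\circ\Xi_i^{-1}\circ\eta'\circ\Xi_i$ shows that $N^i$ is good. The claim follows by induction on $i$.

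\smallskip
{\em Step 2: Attaching a handle.}
Let $S$ be good and polynomially convex, with data $\eta$ and $\beta$. Let $\Delta$ be a smooth closed disc of dimension $1$ or $2$ with $\Delta\cap S=b\Delta$. We claim that $S\cup\Delta$ is good.

If $\dim\Delta=1$, then $\beta$ extends to $\eta(S\cup\Delta)$ by Lemma \ref{coh}(b).

Let $\dim\Delta=2$. By (J) we can compose $\eta$ with an automorphism, close to the identity on $\eta(S)$, so that $\eta(\Delta)$ meets $Y$ transversely at an interior point. After a further small generic translation, $\eta(b\Delta)$ misses $Y$, and $\eta(\Delta)$ meets $Y$ transversely in a nonempty finite set. The surface $\eta(\Delta\bs b\Delta)\bs Y$ is then connected, and $h$ has winding number $\pm1$ on a small loop around any of its punctures. Again $\beta$ extends to $\eta(S\cup\Delta)$ by Lemma \ref{coh}(b).

\smallskip
{\em Step 3: Conclusion.}
Since $K'$ is polynomially convex, there is an exhaustion function $\varrho$ as in (H), having $0$ as a regular value, such that $K'\subset\{\varrho<0\}$ and $\{\varrho\le0\}\subset O$. Its sublevel sets are polynomially convex. The set $\{\varrho\le0\}$ is good, with $\eta=\id$.

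Let $v>0$ be a critical value of positive index, and suppose that $\{\varrho\le s\}$ is good for $0\le s<v$. Apply (H) with $c<v$. By Step 2 the set $\{\varrho\le v-c'\}\cup\Delta$ is good. Hence so is $\{\tau\le s_0\}$ for some small $s_0>0$. For $s\le2c$, the sets $\{\tau\le s\}$ are compact sublevel sets of a plurisubharmonic function on the pseudoconvex Runge domain $\{\varrho<v+3c\}$, so they are polynomially convex. By Step 1 the set $\{\tau\le2c\}$ is good, and therefore so is $\{\varrho\le v+c\}$.

Between the critical values of positive index we apply Step 1 to $\varrho$. After finitely many steps we reach a good sublevel set containing $L$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m_0,m_1,\dots$ be a sequence containing all elements of $M$, and let $Y_0\subset Y_1\subset\cdots$ be an exhaustion of $Y$ by compact sets. Let $\B$ be the unit ball of $\C^2$. We construct inductively automorphisms $\Phi_j$, radii $r_j$ with $r_{j+1}\ge r_j+1$, and classes
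\[
 \alpha_j\in H^1(L_j),\qquad\text{where } L_j=\Phi_j^{-1}(r_j\overline\B).
\]
We may assume that $\e<1$. To begin, take $\Phi_0=\id$ and $\alpha_0=0$, and choose $r_0$ so large that $L_0$ meets $Y$ and contains the $1$-neighborhood of $K$.

Assume that the data with index $j$ have been found. We enlarge $L_j$ in two ways.

\smallskip
(1) Choose a connected compact set $D_j\subset Y$, holomorphically convex in $Y$, that contains $Y_j\cup(L_j\cap Y)$. The connected set $L_j\cup D_j$ is polynomially convex. Indeed, a point outside $L_j\cup Y$ is separated from it by a function $hp^n$, where $p$ is a polynomial equal to $1$ at the point with $|p|<1$ on $L_j$, and $n$ is large. So the part of the hull outside $L_j$ lies in $Y$. By Rossi's local maximum principle this part lies in the hull of $(L_j\cap Y)\cup D_j=D_j$, which is $D_j$.

Since $D_j\subset Y$, formula \eqref{rel} gives $H^1(L_j\cup D_j)=H^1(L_j)$. Thus $\alpha_j$ extends to $L_j\cup D_j$.

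\smallskip
(2) Choose a point $x_j\notin L_j\cup Y$. For small $\delta>0$ the circle
\[
 C_j=\{x_j+(\delta e^{i\theta},\delta e^{-i\theta})\colon\theta\in\R\}
\]
lies in a ball disjoint from $Y$, and a polynomial maps $C_j$ and $L_j\cup D_j$ into disjoint discs. Since $C_j$ is polynomially convex, so is $L_j\cup D_j\cup C_j$. Join $C_j$ to $L_j\cup D_j$ by a smooth arc that meets these sets only at its endpoints, and call the resulting connected set $K_j$. By Stolzenberg's theorem \cite{Sto}, adding smooth arcs to a polynomially convex set preserves polynomial convexity if the restriction map on $\check H^1(\,\cdot\,;\Z)$ is injective. Hence $K_j$ is polynomially convex.

The sheaf $\cF$ is constant on $C_j$, so $H^1(C_j)\cong M$. By Lemma \ref{coh}(b) there is a class $\alpha_j'\in H^1(K_j)$ which restricts to $\alpha_j$ on $L_j$ and to $m_j$ on $C_j$.

\smallskip
Choose $r_{j+1}\ge r_j+1$ with $\Phi_j(K_j)\subset r_{j+1}\B$. Apply Theorem \ref{extension} to $K_j$, $\alpha_j'$ and $L=\Phi_j^{-1}(r_{j+1}\overline\B)$. With the resulting automorphism $\eta$, put $\Phi_{j+1}=\Phi_j\circ\eta^{-1}$. Then $L_{j+1}=\eta(L)$ contains $K_j$ in its interior, and $\alpha_j'$ extends to a class $\alpha_{j+1}\in H^1(L_{j+1})$. Taking $\eta^{-1}$ close enough to the identity on $K_j$, we also have
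\begin{equation}\label{close}
 |\Phi_{j+1}\circ\Phi_j^{-1}-\id|<2^{-j-2}\e\quad\text{on } r_j\overline\B.
\end{equation}
This completes the induction.

By \eqref{close} and the push-out principle \cite[Proposition 5.1]{F99}, the sequence $\Phi_j$ converges locally uniformly on $\Omega=\bigcup_jL_j$ to a biholomorphic map $\Phi\colon\Omega\to\C^2$. Also by \eqref{close}, we have $|\Phi-\id|<\e$ on $K$. Since $Y_j\subset D_j\subset L_{j+1}$ for all $j$, the curve $Y$ lies in $\Omega$.

It remains to study the group $\pi_1(\C^2\bs\Phi(Y))\cong\pi_1(\Omega\bs Y)$. The classes $\alpha_j$ are compatible, and the map $H^1(\Omega)\to\varprojlim H^1(L_j)$ is onto by Milnor's exact sequence. Using Lemma \ref{coh}(a), we obtain a class $\alpha\in H^1(\Omega\bs Y;\cA)$ that restricts to $m_j$ on $C_j$ for every $j$.

Represent $\alpha$ by a crossed homomorphism $a\colon\pi_1(\Omega\bs Y)\to M$, and let $n(\gamma)$ be the winding number of $h$ along a loop $\gamma$. Then $\gamma\mapsto(a(\gamma),n(\gamma))$ is a homomorphism to $M\rtimes\Z$. Let $G$ be its image.

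A meridian of $Y$ is mapped to an element of the form $(m,1)$. Conjugation by this element acts on $M$ by $t$, so $G\cap M$ is a submodule. The circle $C_j$, joined to the base point by a path, is mapped to $(\pm t^{n_j}m_j,0)$ for some $n_j\in\Z$. Hence $G\cap M$ contains every $m_j$, and so $G=M\rtimes\Z$.
\end{proof}

\section{An unknotted disc}\label{sec:disc}

In this section we prove Theorem \ref{disc}. The disc will be a line section of an attracting basin, as in the classical construction of Kasahara and Nishino \cite{Ste}. Call a pair of smooth manifolds {\em standard} if it is diffeomorphic to $(\R^4,\R^2)$. The following lemma is a version for pairs of a well known consequence of the disc theorem \cite{Pal}.

\begin{lemma}\label{union}
Let $A$ be a closed submanifold of a smooth manifold $\Omega$. If $\Omega$ is an increasing union of open sets $U_j$ such that each pair $(U_j,U_j\cap A)$ is standard, then $(\Omega,A)$ is standard.
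\end{lemma}

\begin{proof}
Let $B_r\subset\R^4$ be the closed ball of radius $r$ centered at $0$. By a {\em chart} we mean a smooth embedding $e\colon B_r\to\Omega$ with $e^{-1}(A)=B_r\cap\R^2$. It suffices to show that a chart on $B_r$ extends to a chart on $B_{r+1}$ whose image contains a given compact set. Successive extensions then define the required diffeomorphism.

The compact set and $e(B_r)$ lie in some $U_j$. So we may assume that $(\Omega,A)=(\R^4,\R^2)$ and $e(0)=0$. The maps $e(sx)/s$, $0<s\le1$, give an isotopy through charts between $e$ and the linear map $de_0$. This isotopy is generated by a time dependent vector field tangent to $\R^2$, which we can extend with compact support. Hence $e$ is the restriction of a diffeomorphism of the pair $(\R^4,\R^2)$. Precompose this diffeomorphism with a radial map that is the identity on $B_r$ and expands $B_{r+1}$ sufficiently.
\end{proof}

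\begin{proof}[Proof of Theorem \ref{disc}]
Consider the automorphism and the bidisc
\[
 F(z,w)=\Bigl(z^2+\frac w{10},\ \frac z{10}\Bigr),\qquad
 B=\{|z|<1/2,\ |w|<1/2\}.
\]
On $\overline B$ the map $F$ decreases the maximum norm at least by the factor $3/5$. The basin of attraction of the origin is therefore the increasing union $\Omega=\bigcup_jF^{-j}(B)$. It is biholomorphic to $\C^2$ by \cite[Appendix]{RR}.

Let $H=\C\times\{0\}$ and write $F^j(\zeta,0)=(z_j(\zeta),w_j(\zeta))$. We claim that for all $j\ge0$ and $\zeta\in\C$,
\begin{equation}\label{cone}
 |w_j|\le\tfrac14\max\{|z_j|,\tfrac12\},\qquad
 \text{and}\quad |w_j'|<|z_j'|\ \text{ if }\ |z_j|\ge\tfrac12 .
\end{equation}
This is clear for $j=0$. Assume it for $j$. If $|z_j|<1/2$, then $|z_{j+1}|<1/2$ and $|w_{j+1}|<1/20$. If $|z_j|\ge1/2$, then
\begin{gather*}
 |z_{j+1}|\ge|z_j|\bigl(|z_j|-\tfrac1{40}\bigr)\ge\tfrac4{10}|z_j|=4|w_{j+1}|,\\
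 |z_{j+1}'|\ge\tfrac9{10}|z_j'|>\tfrac1{10}|z_j'|=|w_{j+1}'|.
\end{gather*}
This proves \eqref{cone}. The first of these estimates also shows that $|z_j|\ge2$ for all $j$ when $|\zeta|\ge2$. Hence $\Omega\cap H$ is bounded.

Fix $j$ and let $H_j=F^j(H)$. The pair $(\C^2,H_j)$ is standard, being the image of $(\C^2,H)$ under $F^j$. The polynomial $z_j$ is proper, and by \eqref{cone} it has no critical values in $\{|z|\ge r\}$ for some $r<1/2$.

Over $\{|z|>r\}$ we can therefore lift the radial vector field of the $z$-plane to a vector field on $\C^2$ which is tangent to $H_j$, and whose vertical component has support proper over the $z$-plane. Use its flow to lift a radial diffeomorphism $\{|z|<1/2\}\to\C$ that is the identity near $\{|z|\le r\}$. This shows that the part of $(\C^2,H_j)$ over $\{|z|<1/2\}$ is a standard pair.

By \eqref{cone}, this part of $H_j$ lies in $\{|w|\le1/8\}$. A diffeomorphism of the $w$-plane onto $\{|w|<1/2\}$ that is the identity on $\{|w|\le1/4\}$ now shows that $(B,B\cap H_j)$ is standard. Applying $F^{-j}$, we see that $(F^{-j}(B),F^{-j}(B)\cap H)$ is standard.

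By Lemma \ref{union} the pair $(\Omega,\Omega\cap H)$ is standard. In particular, $\Omega\cap H$ is a bounded simply connected planar domain, so it is biholomorphic to $\D$. Its image under a biholomorphism $\Omega\to\C^2$ is the required disc.
\end{proof}

Theorem \ref{main} prescribes a quotient of the fundamental group, but our construction gives no control of the kernel. This suggests the following question.

\begin{problem}
Which groups occur as fundamental groups of complements of properly embedded complex lines in $\C^2$? Can such a group be nonabelian and finitely generated?
\end{problem}

\end{document}
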